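\documentclass[11pt, oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\title{Density of crystabelline points of fixed weight via a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Aone}{\mathbb{A}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
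\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}

\begin{document}

\begin{abstract}
We prove that the crystabelline lifts with a fixed regular Hodge--Tate weight are Zariski dense in the framed deformation ring of any $d$-dimensional mod $p$ Galois representation of any $p$-adic field. This was known for $p\nmid 2d$ by automorphic methods. Our argument is local and also applies to trianguline lifts with arbitrary prescribed Sen weights. It rests on a maximum principle for bounded functions on the trianguline variety.
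\end{abstract}
\maketitle

\section*{Introduction}
Fix a $p$-adic field $K$ of degree $n$ over $\QQ_p$ and a coefficient field $L/\QQ_p$, finite and containing all conjugates of $K$, with ring of integers $\cO$ and residue field $k$. To a continuous representation $\rhobar\colon G_K\to\GL_d(k)$ one attaches its framed deformation ring $R$ over $\cO$ and the rigid generic fibre $\fX$ of $\Spf R$. A point $x\in\fX(\Qpbar)$ is a lift $\rho_x$ of $\rhobar$. By work of Colmez, Kisin, Chenevier, Nakamura and Iyengar \cite{Col08,Kis10,Che13,Nak14,Iye20}, completed by Böckle, Iyengar and Pa\v{s}k\=unas in \cite{BIP23b}, the crystalline points are Zariski dense in $\fX$.

These results depend on letting the Hodge--Tate weights vary. If we fix the weights and let the ramification grow instead, then all the points lie in one fibre of the Sen polynomial, and so they are never dense in $\fX$. They can still be dense in $\Spec R$, because only bounded functions are then allowed. The basic example is
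$$\log(1+T),$$
which vanishes at all finite order characters of $\ZZ_p$, whereas no non-zero element of $\ZZ_p[[T]]$ does.

Recall that a representation is called crystabelline if it becomes crystalline over an abelian extension. Hellmann and Schraen \cite{HS16} showed that the crystabelline points of a fixed regular weight are dense when $p\nmid 2d$ and $\rhobar$ is absolutely irreducible with $\rhobar\not\cong\rhobar(1)$. For two-dimensional potentially Barsotti--Tate representations of $G_{\QQ_p}$ the question had been raised by Colmez. The hypotheses on $\rhobar$ were removed in \cite{EP20} and \cite[\S 6]{BIP23a}. All of these proofs globalise $\rhobar$ and use Taylor--Wiles patching, and they all assume $p\nmid 2d$. We give a local proof which needs no hypothesis.

Let $\Sigma_K$ be the set of embeddings $K\to L$. For $\bk\in\ZZ^{\Sigma_K}$ write $\sigma^{\bk}=\prod_\sigma\sigma^{k_\sigma}$, and call such characters of $K^\times$ or $\cO_K^\times$ algebraic. A tuple $\omega=(\omega_1,\dots,\omega_d)$ of characters of $\cO_K^\times$ is called \textbf{generic} if
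$$\prod_{j\in J}\omega_j\prod_{j\in J'}\omega_j^{-1}$$
is not algebraic for any two distinct subsets $J,J'\subseteq\{1,\dots,d\}$ of the same size. For any tuple $\kappa$ of $d$ continuous characters $\cO_K^\times\to\Qpbar^\times$, let $\cW_\kappa$ be the set of generic tuples $\kappa\chi$ with $\chi$ of finite order. Let $S_\kappa\subset\fX(\Qpbar)$ be the set of those $x$ for which $\rho_x$ has a triangulation whose parameter restricts on $\cO_K^\times$ to an element of $\cW_\kappa$. We denote by $\Xtri$ the trianguline variety of $\rhobar$ (see section \ref{sec:tri}).

\begin{introtheorem}\label{thm:intro}
Let $p$, $K$, $d$ and $\rhobar$ be arbitrary. Let $\kappa$ be as above, and let $\bk=(k_{\sigma,1}>\dots>k_{\sigma,d})_{\sigma\in\Sigma_K}$ be a regular Hodge--Tate weight.
\begin{enumerate}[(i)]
\item Every $f\in R[1/p]$ satisfies
$$\sup_{x\in S_\kappa}\abs{f(x)}=\sup_{(x,\delta)\in\Xtri}\abs{f(x)}.$$
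\item The set $S_\kappa$ is Zariski dense in $\Spec R$. In particular, so is the set of trianguline points with any prescribed Sen weights in $\Qpbar$.
\item The crystabelline points of weight $\bk$ are Zariski dense in $\Spec R$.
\item Let $\psi\colon G_K\to\cO^\times$ be a de Rham lift of $\det\rhobar$ with weights $(\sum_ik_{\sigma,i})_\sigma$, and let $R^\psi$ be the quotient of $R$ on which the determinant is $\psi$. The crystabelline points of weight $\bk$ and determinant $\psi$ are Zariski dense in $\Spec R^\psi[1/p]$.
\item Every lift of $\rhobar$ to an Artinian local $\cO$-algebra with residue field $k$ arises by base change from a lift to a reduced finite flat local $\cO$-algebra all of whose $\Qpbar$-points are crystabelline of weight $\bk$.
\end{enumerate}
\end{introtheorem}

Part (iii) settles the case $p\mid 2d$ left open by the works cited above. It covers, for instance, the potentially Barsotti--Tate lifts of a two-dimensional $\rhobar$ over any $2$-adic field. As far as we know, (i) and the general form of (ii) are new for $p\nmid 2d$ as well. We use the density theorem of \cite{BIP23b}, whose proof is also local, to pass from (i) to (ii).

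The proof of (i) has three steps. We first show that trianguline representations with parameter in an affinoid stay uniformly close to the reduced Emerton--Gee stack. That stack has exactly the dimension needed to make $\Xtri$ finite over a Fredholm hypersurface in the sense of Coleman and Mazur \cite{CM98}. The second step deduces that the supremum of $\abs{f\alpha}$, where $\alpha$ plays the role of the $U_p$-eigenvalue, can be computed over the weights in $\cW_\kappa$. Finally, a point of such a weight either comes from an actual triangulation or can be modified into a point with the same Galois representation and larger $\abs{\alpha}$. Points of the second kind therefore do not contribute to the supremum.

The estimates in the first step are variants of those of Cherbonnier and Colmez \cite{CC98}. The reduced stack is also used to prove finiteness results, for global deformation rings, in \cite{EGPZ26}. The density of finite order characters is the principle underlying \cite{HS16}, and the modification in the last step is the Galois counterpart of Coleman's $\theta$-operator \cite{Cole96} and of the companion points of \cite{BHS19}. Our method says nothing about the supercuspidal points considered in \cite{EP20}. It also leaves open the density of de Rham points of a fixed irregular weight, since for such weights the points of $S_\kappa$ need not be de Rham.

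\section{Preliminaries}
We normalise $v(p)=1$ and $\abs{\cdot}=p^{-v}$, and we fix a uniformiser $\pi_K$ of $K$. The cyclotomic character has Hodge--Tate weight $1$. Points of rigid spaces are $\Qpbar$-points, and an empty supremum of absolute values is $0$.

\subsection{$(\varphi,\Gamma)$-modules}
Let $\Gamma=\Gal(K(\mu_{p^\infty})/K)$ and let $k'$ be the residue field of $K(\mu_{p^\infty})$. Choose $T\in\mathbf{A}_K^\dagger$ lifting a uniformiser of the field of norms. This identifies the field of norms with $k'((T))$, whose valuation we call $\ord$. Put $\xi=[\varepsilon]-1\in\mathbf{A}_K^\dagger$.

Let $E/L$ be a finite extension into which $W(k')$ embeds. For an interval $J\subset(0,\infty)$, let $\cR_E^J$ be the ring of Laurent series in $T$ with coefficients in $W(k')\otimes_{\ZZ_p}E$ which converge for $v(T)\in J$. Let $\cA_E^r\subset\cR_E^{(0,r]}$ be the subring of series with coefficients in $W(k')\otimes_{\ZZ_p}\cO_E$. We set
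$$\cR_E=\bigcup_r\cR_E^{(0,r]},\qquad \cA_E^\dagger=\bigcup_r\cA_E^r,\qquad \cF_s=\cR_E^{[s,s]}.$$
These rings are products indexed by the embeddings $W(k')\to E$, and $\varphi$ and $\Gamma$ permute the factors. \emph{Valuations and bases are always taken factor by factor, and a formula involving $\varphi$ or an element of $\Gamma$ compares a factor with its image.}

With this convention we have the multiplicative Gauss valuations
$$w_s\Big(\sum a_iT^i\Big)=\min_i\,(v(a_i)+is),$$
which are concave and continuous in $s$. If $s$ is irrational, then each non-zero element of a factor of $\cF_s$ has a single dominant term, so that this factor is a complete valued field. For $f\in\cA_E^r$, concavity on $[0,r]$ gives $w_s(f)\geq-cs$ with $c$ depending on $f$. If the reduction $\bar f$ is non-zero, then $w_s(f)=s\ord(\bar f)$ for small $s$.

\begin{lem}\label{lem:rings}
There are $r_K,c_0>0$, independent of $E$, such that for $s\leq r_K$:
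\begin{enumerate}[(i)]
\item $\Gamma$ acts on $\cF_s$ by isometries and $\varphi\colon\cF_s\to\cF_{s/p}$ is an isometry.
\item $\cF_{s/p}=\bigoplus_{i=0}^{p-1}(1+\xi)^i\varphi(\cF_s)$, we have $w_{s/p}(1+\xi)=0$, and the projections to the summands lower valuations by at most $c_0s$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is standard (cf.\ \cite{CC98}, \cite[\S 2.2]{KPX14}). For small $s$ we have $w_{s/p}(\varphi(T)/T^p-1)>0$, so $1,T,\dots,T^{p-1}$ is an orthogonal basis of $\cF_{s/p}$ over $\varphi(\cF_s)$. Both $(T^i)_i$ and $((1+\xi)^i)_i$ are bases of $\mathbf{A}_K^\dagger$ over $\varphi(\mathbf{A}_K^\dagger)$. Now apply the bound $w_s(f)\geq-cs$ to the entries of the two transition matrices.
\end{proof}

\begin{lem}\label{lem:gamma}
For $a\gg0$ let $\gamma\in\Gamma$ be the element with $\chi_{\mathrm{cyc}}(\gamma)=1+p^a$, and put $\beta=p^{a-1}\ord(\bar\xi)$. Then $\gamma$ acts trivially on $k'$. For all $s$ below a bound depending only on $K$ and $a$, we have
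\begin{align*}
w_s(\gamma f-f)&\geq w_s(f)+(\beta+1)s &&\text{for } f\in\cF_s,\\
w_s\big((1+\xi)^{ip^{a-1}}-1\big)&=\beta s &&\text{for } 0<i<p.
\end{align*}
\end{lem}
\begin{proof}
The first claim holds because $k'$ is finite, and the last formula follows by reducing modulo $p$. For the inequality it suffices to show that $\ord(\gamma T/T-1)\geq\beta+1$ in $k'((T))$. Write $\bar\xi=F(T)$. Then $F'\neq0$, since $k'((T))$ is separable over $\FF_p((\bar\xi))$. Moreover
$$\gamma\bar\xi-\bar\xi\equiv F'(T)(\gamma T-T)\pmod{(\gamma T-T)^2}.$$
The left-hand side has order $p\beta$, and $\ord(\gamma T-T)\to\infty$ as $a\to\infty$. Hence $\ord(\gamma T-T)=p\beta-\ord F'$ for large $a$, and this is eventually at least $\beta+2$.
\end{proof}

By \cite{CC98}, a representation $\rho\colon G_K\to\GL_d(\cO_E)$ gives an étale $(\varphi,\Gamma)$-module $D^\dagger(\rho)$, free over $\cA_E^\dagger$, whose $p$-adic completion is Fontaine's module. We put $D(\rho)=\cR_E\otimes D^\dagger(\rho)$. A \textbf{triangulation} with parameter $\delta=(\delta_1,\dots,\delta_d)$ is an increasing filtration of $D(\rho)$ by $(\varphi,\Gamma)$-submodules with $\gr_j\cong\cR_E(\delta_j)$. Here the $\delta_j\colon K^\times\to E^\times$ are continuous characters, and we allow ourselves to enlarge $E$.

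\begin{thm}\label{thm:KPX}\leavevmode
\begin{enumerate}[(i)]
\item Let $M$ be a $(\varphi,\Gamma)$-module over the relative Robba ring $\cR_A$ of an affinoid algebra $A$. There is a complex $[C^0\to C^1\to C^2]$ of finite projective $A$-modules which computes the cohomology of $M$, compatibly with base change to any affinoid $A$-algebra.
\item $\Hom(\cR_E(\eta),\cR_E(\eta'))\neq0$ if and only if $\eta=\eta'\sigma^{\mathbf{l}}$ with all $l_\sigma\geq0$.
\end{enumerate}
\end{thm}
\begin{proof}
For (i) see \cite[Theorems 4.4.3 and 4.4.5]{KPX14}. For (ii) see \cite[Proposition 2.14]{Nak09} or \cite[Proposition 6.2.8]{KPX14}.
\end{proof}

\subsection{The trianguline variety}\label{sec:tri}
Let $\cT$ and $\cW$ be the rigid spaces over $L$ of $d$-tuples of continuous characters of $K^\times$ and of $\cO_K^\times$ respectively. We call the image of $\delta\in\cT$ in $\cW$ its \textbf{weight}. The space $\cW$ is a finite union of open polydiscs of dimension $nd$, and the functions
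$$\alpha_i(\delta)=(\delta_1\cdots\delta_i)(\pi_K),\qquad 1\leq i\leq d,$$
identify $\cT$ with $\cW\times\Gm^d$. We put
$$\alpha=\alpha_1\cdots\alpha_d,\qquad m=d^2+\frac{nd(d-1)}{2}.$$

A parameter $\delta$ is \textbf{regular} if for $i\neq j$ the character $\delta_i/\delta_j$ is not of the form $\sigma^{-\mathbf{l}}$ or $\chi_{\mathrm{cyc}}\sigma^{\mathbf{l}}$ with all $l_\sigma\geq0$. Every parameter of generic weight is regular. Let $U\subset\fX\times\cT$ be the set of pairs $(x,\delta)$ such that $\delta$ is regular and is the parameter of a triangulation of $D(\rho_x)$. The \textbf{trianguline variety} $\Xtri$ is the reduced Zariski closure of $U$.

\begin{thm}\label{thm:tri}\leavevmode
\begin{enumerate}[(i)]
\item $\Xtri$ is equidimensional of dimension $m+nd$, and $U$ is Zariski open and dense in it.
\item If $(x,\delta)\in\Xtri$, then $D(\rho_x)$ has a triangulation with a parameter $\delta'$ such that all $\delta'_i/\delta_i$ are algebraic.
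\item An element of $R$ which vanishes on the image of $U$ in $\fX$ is zero.
\end{enumerate}
\end{thm}
\begin{proof}
Part (i) is \cite[Théorème 2.6]{BHS17} and part (ii) is \cite[Theorem 6.3.13]{KPX14}. For (iii), the crystalline points of regular weight are Zariski dense in $\fX$ by \cite[Theorem 1.1]{BIP23b}. The benign points are Zariski dense in the crystalline locus of each regular weight, by \cite[Lemma 4.2]{Nak14} (cf.\ \cite[\S 4]{BIP23b}). At a benign point no ratio of two of the $d$ eigenvalues of the linearised Frobenius is $1$ or the cardinality of the residue field of $K$. Its triangulations therefore have regular parameters, and it lies in the image of $U$. Finally, $R$ is reduced and $\cO$-flat by \cite{BIP23a}.
\end{proof}

By (i), the set $U$ meets every non-empty admissible open subset of $\Xtri$. For $(x,\delta)\in U$ the module $\cR_E(\delta_1\cdots\delta_i)$ embeds into the étale module $\bigwedge^iD(\rho_x)$, with equality for $i=d$, so its slope is non-negative. It follows that
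\begin{equation}\label{eq:alpha}
\abs{\alpha_i}\leq1\quad\text{on }\Xtri\text{ for all } i.
\end{equation}

\subsection{The Emerton--Gee stack}
Let $\cX_d$ be the stack over $\Spf\ZZ_p$ of projective étale $(\varphi,\Gamma)$-modules of rank $d$ for $K$. If $A$ is any $\FF_p$-algebra, then a free étale $\varphi$-module of rank $d$ over $(k'\otimes_{\FF_p}A)((T))$ with a commuting, semilinear and $T$-adically continuous action of $\Gamma$ defines an $A$-point of $\cX_d$. In \cite{EG23} the cyclotomic $\ZZ_p$-extension is used in place of $K(\mu_{p^\infty})$. One passes between the two by finite Galois descent.

\begin{thm}\label{thm:EG}\leavevmode
\begin{enumerate}[(i)]
\item $\cX_d$ is a limit preserving Noetherian formal algebraic stack. Its underlying reduced substack $\cX_{d,\mathrm{red}}$ is of finite type over $\FF_p$ and equidimensional of dimension $nd(d-1)/2$.
\item The universal lift defines a morphism $\Spf R\to\cX_d$. The pullback of $\cX_{d,\mathrm{red}}$ along it is $\Spf R/I$ for an ideal $I$ with $\dim R/I=m$.
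\end{enumerate}
\end{thm}
\begin{proof}
For (i) see \cite[Theorem 1.2.1 and \S 3.2]{EG23}. Part (ii) follows from (i) because $R$ is a versal ring and the framing contributes $d^2$ to the dimension; see \cite[\S 3.6 and \S 8.3]{EG23}.
\end{proof}

\section{Trianguline representations with bounded parameter}
Throughout this section we fix an affinoid subdomain $\Omega\subset\cT$. We call $x\in\fX$ \textbf{$\Omega$-trianguline} if $D(\rho_x)$ has a triangulation with parameter in $\Omega$. Our aim is to show that the elements of $I$ are uniformly small at these points. By a \emph{constant} we mean a number which depends only on $K$, $d$ and $\Omega$. In particular, it depends neither on $x$ nor on the field $E$.

\subsection{A family containing all extensions}

\begin{lem}\label{lem:family}
There are an affinoid algebra $A$ and a $(\varphi,\Gamma)$-module $M$ over $\cR_A$ with a filtration whose graded pieces are projective of rank one, such that every $(\varphi,\Gamma)$-module having a triangulation with parameter in $\Omega$ is isomorphic, after enlarging $E$, to a fibre of $M$.
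\end{lem}
\begin{proof}
We start from $A=\cO(\Omega)$ and $M_1=\cR_A(\delta_1)$, where $\delta$ is the universal parameter. Suppose that $M_{j-1}$ has been constructed, and let $C^\bullet$ be the complex attached to $M_{j-1}(\delta_j^{-1})$ by Theorem \ref{thm:KPX}. Write $C^1$ as a direct summand of $A^l$. The $1$-cocycles form a closed subscheme of affine $l$-space over $A$ which is stable under scaling. Let $A'$ be the affinoid algebra of its intersection with the closed unit polydisc. The tautological cocycle defines an extension $M_j$ of $\cR_{A'}(\delta_j)$ by the base change of $M_{j-1}$. Every extension class at a point of $A$ has a non-zero multiple which comes from a point of $A'$, and rescaling a class does not change the isomorphism class of its middle term. Now replace $A$ by $A'$ and continue.
\end{proof}

The module $M$ and its filtration are defined over some annulus $0<v(T)\leq r_1$. Fix an irrational number $r_0<\min(r_1,r_K)$. For a fibre $D$ of $M$ and $s\leq r_0$ we obtain a free $\cR_E^{(0,s]}$-module $D^{(0,s]}$ and a free $\cF_s$-module $D_s$. Both are filtered, and $D_{s/p}=\cF_{s/p}\otimes_{\varphi,\cF_s}D_s$. The graded pieces $\gr_jD_s$ have rank one. It therefore makes sense to say that an operator on them raises valuations by a given amount.

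\begin{lem}\label{lem:gap}
There are $a,\gamma,\beta$ as in Lemma \ref{lem:gamma} and an irrational constant $r\leq r_0$, all independent of the fibre $D$, such that for $s\in\{r,r/p,r/p^2,\dots\}$ and all $j$:
\begin{enumerate}[(i)]
\item $\gamma-1$ raises valuations on $\gr_jD_s$ by at least $(\beta+1)s$.
\item For $0<i<p$, the operator $(1+\xi)^{ip^{a-1}}\gamma-1$ is bijective on $\gr_jD_s$ and raises valuations by exactly $\beta s$.
\end{enumerate}
\end{lem}
\begin{proof}
Restrict $\gr_jM$ to a closed annulus with rational radii which contains the circle $v(T)=r_0$. We obtain a finite module over an affinoid algebra with a continuous action of $\Gamma$. Let $y_1,\dots,y_l$ be generators. By the open mapping theorem, for large $a$ we can write $\gamma y_i-y_i=\sum_{i'}f_{ii'}y_{i'}$ with all $f_{ii'}$ of spectral norm at most $1/p$. In a given fibre and a given factor of $\cF_{r_0}$, let $y$ be an image of one of the $y_i$ with the least valuation. Then $y$ generates $\gr_jD_{r_0}$ and $w_{r_0}(\gamma y/y-1)\geq1$. For $s=r_0/p^t$ the generator $\varphi^t(y)$ of $\gr_jD_s$ satisfies the same inequality for $w_s$.

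Having fixed $a$, choose $r=r_0/p^t$ so small that $(\beta+1)r\leq1$ and that Lemma \ref{lem:gamma} applies to all $s\leq r$. This gives (i). Put $u=(1+\xi)^{ip^{a-1}}$. Then (ii) follows from $u\gamma-1=(u-1)+u(\gamma-1)$ and $w_s(u-1)=\beta s$.
\end{proof}

\subsection{Valuations attached to a lattice}
Let $x$ be $\Omega$-trianguline. Choose $E$ large enough, identify $D=D(\rho_x)$ with a fibre of $M$, and write $D^\dagger=D^\dagger(\rho_x)$. Let $b$ be a basis of $D^\dagger$. For small $s$ it is a basis of $D^{(0,s]}$, and we let $w_s^b(y)$ be the least valuation of the coordinates of $y\in D_s$. The matrices of $\varphi$ and of any $g\in\Gamma$ in this basis lie in $\GL_d(\cA_E^\dagger)$. Hence, uniformly in $y\neq0$,
\begin{equation}\label{eq:almost}
w^b_{s/p}(\varphi y)=w_s^b(y)+O(s),\qquad w_s^b(gy)=w_s^b(y)+O(s).
\end{equation}
The implied bounds, and the range of $s$, depend on $x$, $b$ and $g$.

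\begin{defn}
For $0<s\leq r$ and $y\in D_s$ we put
$$w_s(y)=\lim_{t\to\infty}w^b_{s/p^t}(\varphi^ty).$$
We define $w_s$ on $\bigwedge^dD_s$ in the same way, starting from $b_1\wedge\dots\wedge b_d$. For a tuple $y=(y_1,\dots,y_d)$ we abbreviate $\det y=y_1\wedge\dots\wedge y_d$.
\end{defn}

\begin{lem}\label{lem:val}
The limit exists and makes $D_s$ a Banach module with $w_s(fy)=w_s(f)+w_s(y)$ for $f\in\cF_s$. Moreover:
\begin{enumerate}[(i)]
\item $w_s=w_s^b+O(s)$ as $s\to0$, both on $D_s$ and on $\bigwedge^dD_s$.
\item $\varphi$ and the elements of $\Gamma$ are isometries.
\item $w_s(\det y)\geq\sum_iw_s(y_i)$.
\item Let $r'\leq r$. The function $s\mapsto w_s(y)$ on $(0,r']$ is concave if $y\in D^{(0,r']}$, and it is affine if $y$ is a generator of $\bigwedge^dD^{(0,r']}$.
\end{enumerate}
\end{lem}
\begin{proof}
The existence of the limit, (i) and (ii) follow from \eqref{eq:almost}, since $\sum_ts/p^t$ converges. The remaining properties hold for $y\mapsto w^b_{s/p^t}(\varphi^ty)$ and pass to the limit. For the last one, note that if $f$ is a unit then both $w_s(f)$ and $-w_s(f)=w_s(f^{-1})$ are concave.
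\end{proof}

The next proposition says that the inequality in (iii) can be reversed, for a suitable basis, up to a constant. This is where the triangulation is needed.

\begin{prop}\label{prop:defect}
There is a constant $c_2>0$ such that $D_r$ has a basis $y$ with
$$w_r(\det y)\leq\sum_iw_r(y_i)+c_2r.$$
\end{prop}
\begin{proof}
Let $s\in\{r,r/p,\dots\}$. We have
$$D_{s/p}=\bigoplus_{i=0}^{p-1}D^{(i)},\qquad D^{(i)}=(1+\xi)^i\varphi(D_s),$$
compatibly with the filtration. Let $\Pi$ be the projection onto $D^{(0)}$ and put $c_1=c_0+\beta+1$. We claim that
\begin{equation}\label{eq:projection}
w_{s/p}(\Pi y)\geq w_{s/p}(y)-dc_1s\qquad\text{for all } y\in D_{s/p}.
\end{equation}
We prove this by expressing $\Pi$ through the resolvent of $N=\gamma-1$.

Put $\nu=(\beta+\frac12)s$. For a Banach space $B$ with valuation $w$, let $B\{\lambda\}$ be the space of series $\sum_{l\in\ZZ}y_l\lambda^l$ with $w(y_l)+l\nu\to\infty$ as $\abs{l}\to\infty$. We give it the valuation $\min_l(w(y_l)+l\nu)$. This construction is compatible with closed subspaces and with quotient valuations.

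The operator $N$ preserves each $D^{(i)}$, and under the isometry $D_s\cong D^{(i)}$ it corresponds to $(1+\xi)^{ip^{a-1}}\gamma-1$. By Lemma \ref{lem:gap}, the operator $\lambda-N$ is invertible on $(\gr_jD^{(i)})\{\lambda\}$, with inverse
\begin{equation}\label{eq:resolvent}
\sum_{l\geq0}\lambda^{-l-1}N^l\quad\text{if } i=0,\qquad\qquad-\sum_{l\geq0}\lambda^lN^{-l-1}\quad\text{if } i\neq0.
\end{equation}
These inverses lower valuations by at most $\nu$. The quotient valuation on $\gr_jD_{s/p}$ agrees, up to a shift, with the Gauss valuation of the coordinate. So by Lemma \ref{lem:rings}, $(\lambda-N)^{-1}$ lowers valuations on $(\gr_jD_{s/p})\{\lambda\}$ by at most $c_1s$.

Since $\gamma$ is an isometry of $D_{s/p}$, the operator $\lambda-N$ does not lower valuations on $D_{s/p}\{\lambda\}$. To solve $(\lambda-N)z=y$ in $(\Fil_j)\{\lambda\}$, we solve it in the graded piece, lift the solution with an arbitrarily small loss of valuation, and subtract. By induction on $j$, we find that $\lambda-N$ is bijective on $D_{s/p}\{\lambda\}$ and that its inverse lowers valuations by at most $dc_1s$.

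The same dévissage, applied to \eqref{eq:resolvent} inside each $D^{(i)}$, shows the following. For $y\in D^{(i)}$ with $i\neq0$, the series $(\lambda-N)^{-1}y$ involves only non-negative powers of $\lambda$. For $y\in D^{(0)}$ it involves only negative powers, and comparing constant terms shows that its coefficient of $\lambda^{-1}$ is $y$. Thus for every $y\in D_{s/p}$ the coefficient of $\lambda^{-1}$ in $(\lambda-N)^{-1}y$ is $\Pi y$. This proves \eqref{eq:projection}.

Now choose generators $\bar y_j$ of $\gr_jD_s$ and put
$$\Delta_s=w_s(\bar y_1\wedge\dots\wedge\bar y_d)-\sum_jw_s(\bar y_j),$$
where $w_s(\bar y_j)$ is the quotient valuation. This number does not depend on the generators. Its analogue for $w_s^b$ is zero, because the filtration meets the unit ball of $w_s^b$ in a flag of direct summands. So $\Delta_s\to0$ as $s\to0$, by Lemma \ref{lem:val}(i).

If $y\in\Fil_jD_{s/p}$ lifts $\varphi(\bar y_j)$, then $\Pi y=\varphi(y')$ for a lift $y'\in\Fil_jD_s$ of $\bar y_j$. By \eqref{eq:projection} we obtain $w_s(\bar y_j)\geq w_{s/p}(\varphi\bar y_j)-dc_1s$, and hence
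$$\Delta_s\leq\Delta_{s/p}+d^2c_1s.$$
Summing over $s=r/p^t$ gives $\Delta_r\leq2d^2c_1r$. We can now take $c_2=2d^2c_1+1$ and let $y_j$ be a lift of $\bar y_j$ of nearly maximal valuation.
\end{proof}

\subsection{Bounded bases}
We next look for a basis which is adapted to $w_r$ and to the lattice $D^\dagger$ at the same time. The first step is the usual factorisation argument (cf.\ \cite[\S 6]{Ked04}).

\begin{lem}\label{lem:glue}
There is a basis of $D^{(0,r]}$ which is also a basis of $D^\dagger$.
\end{lem}
\begin{proof}
Let $b'$ be a basis of $D^{(0,r]}$. For a small irrational $s$ we have $b=b'H$ with $H\in\GL_d(\cR_E^{(0,s]})$. We work in one factor. Each non-zero element of the field $\cF_s$ is the product of a monomial and an element $u$ with $w_s(u-1)>0$. The group $\SL_d(\cF_s)$ is generated by elementary matrices, so it contains $\SL_d(E[T^{\pm1}])$ as a dense subgroup. Hence $H=H_0H_1$ with $H_0\in\GL_d(E[T^{\pm1}])$ and $w_s(H_1-1)>0$.

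By successive approximation, $H_1=H_+H_-$ with $w_s(H_\pm-1)>0$, where $H_+$ involves only non-negative powers of $T$ and $H_--1$ involves only negative powers. Then $H_+\in\GL_d(\cR_E^{[s,r]})$ and $H_-\in\GL_d(\cA_E^s)$. The matrix $H_0H_+=HH_-^{-1}$ and its inverse converge on $[s,r]$ and on $(0,s]$. So $b'H_0H_+=bH_-^{-1}$ is a basis of the required kind.
\end{proof}

\begin{prop}\label{prop:basis}
There are a constant $c_3>0$ and a common basis $e$ of $D^\dagger$ and $D^{(0,r/2]}$ such that for $0<s\leq r/2$
$$w_s(e_i)\geq0\quad\text{for all } i,\qquad\qquad 0\leq w_s(\det e)\leq c_3s.$$
Consequently, the coordinates $f_i$ of any $y=\sum f_ie_i\in D_s$ satisfy
\begin{equation}\label{eq:cramer}
w_s(f_i)\geq w_s(y)-c_3s.
\end{equation}
\end{prop}
\begin{proof}
We again work in one factor. Let $\pi$ be a uniformiser of $E$, let $k_E$ be its residue field, and let $\mathbf{D}$ be the $\cA_E^r$-span of a basis as in Lemma \ref{lem:glue}. Since $\mathbf{D}[1/p]$ is dense in $D_r$, we may assume that the basis $y$ of Proposition \ref{prop:defect} lies in $\mathbf{D}$. The function $s\mapsto w_s(\det y)$ is continuous on $(0,r]$ by Lemma \ref{lem:val}(iv). We can therefore choose $\theta\in(\frac12,1)$, depending on $x$, such that
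\begin{equation}\label{eq:theta}
w_{\theta r}(\det y)\leq\theta\sum_iw_r(y_i)+(c_2+1)r.
\end{equation}

On the $k_E((T))$-vector space $\mathbf{D}/\pi$ define $\bar w(\bar z)$ as the supremum of $w_r(z)$ over all lifts $z\in\mathbf{D}$. It is finite for $\bar z\neq0$, because $w_r(f)\leq r\ord(\bar f)$ for $f\in\cA_E^r$. For $u\in k_E((T))$ let $[u]\in\cA_E^r$ be its coefficientwise Teichmüller lift, so that $w_r([u])=r\ord(u)$. Using $[u]$ and $[u^{-1}]$ we see that $\bar w(u\bar z)=r\ord(u)+\bar w(\bar z)$. As $k_E((T))$ is a local field, $\bar w$ has an orthogonal basis $\bar e$. After multiplying by powers of $T$ we may assume that $0<\bar w(\bar e_i)\leq r$. Choose $\eta>0$ smaller than $(1-\theta)v(\pi)$ and than all $\bar w(\bar e_i)$, and choose lifts $e_i\in\mathbf{D}$ with
$$w_r(e_i)\geq\bar w(\bar e_i)-\eta>0.$$

Let $z=z_0\in\mathbf{D}$. Define $u_{il}\in k_E((T))$ and $z_l\in\mathbf{D}$ recursively by
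$$z_l=\sum_i[u_{il}]e_i+\pi z_{l+1}.$$
Orthogonality gives $w_r([u_{il}])+\bar w(\bar e_i)\geq w_r(z_l)$. Hence $w_r([u_{il}])\geq w_r(z_l)-r$ and $w_r(\pi z_{l+1})\geq w_r(z_l)-\eta$. It follows that
$$w_r(\pi^l[u_{il}])\geq w_r(z)-r-l\eta,\qquad w_0(\pi^l[u_{il}])\geq lv(\pi),$$
and by concavity
$$w_{\theta r}(\pi^l[u_{il}])\geq\theta w_r(z)-r+l\big((1-\theta)v(\pi)-\eta\big).$$
So $f_i=\sum_l\pi^l[u_{il}]$ converges in $\cA_E^{\theta r}$, and
$$z=\sum_if_ie_i\qquad\text{with}\qquad w_{\theta r}(f_i)\geq\theta w_r(z)-r.$$
In particular $e$ is a basis of $\cA_E^{\theta r}\otimes\mathbf{D}$, and therefore of $D^\dagger$ and of $D^{(0,\theta r]}$. Taking $z=y_1,\dots,y_d$ we get
$$w_{\theta r}(\det y)\geq w_{\theta r}(\det e)+\theta\sum_iw_r(y_i)-dr.$$
Together with \eqref{eq:theta} this yields $w_{\theta r}(\det e)\leq c_3\theta r$ for $c_3=2(c_2+d+1)$.

Because $e$ is a basis of $D^\dagger$, Lemma \ref{lem:val}(i) shows that $w_s(e_i)$ and $w_s(\det e)$ tend to $0$ with $s$. The former is concave and the latter is affine, so the asserted bounds follow from those at $r$ and $\theta r$ and from Lemma \ref{lem:val}(iii). Finally, $f_i\det e$ is obtained from $\det e$ by replacing $e_i$ with $y$, so Lemma \ref{lem:val}(iii) also gives \eqref{eq:cramer}.
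\end{proof}

\subsection{Reduction modulo a small power of $p$}

\begin{thm}\label{thm:tube}
There is $\epsilon>0$ such that $v(f(x))\geq\epsilon$ for all $f\in I$ and all $(x,\delta)\in\Xtri$ with $\delta\in\Omega$.
\end{thm}
\begin{proof}
It suffices to prove the inequality at the $\Omega$-trianguline points. Indeed, the locus where $\delta\in\Omega$ and $v(f(x))<\epsilon$ is admissible open in $\Xtri$, so it is empty as soon as it does not meet $U$.

Let $x$ be $\Omega$-trianguline, let $e$ be as in Proposition \ref{prop:basis}, and put $s=r/p^2$. Let $\Phi,G_g\in\GL_d(\cA_E^\dagger)$ be the matrices of $\varphi$ and of $g\in\Gamma$ in the basis $e$. Since $\varphi$ and $g$ are isometries and $ps\leq r/2$, the entries of $\Phi$ and $G_g$ have $w_s\geq-c_3s$ by \eqref{eq:cramer}. Furthermore
$$w_s(\det\Phi)=w_{ps}(\det e)-w_s(\det e)\leq c_3ps.$$
So for a constant integer $c_4\geq c_3(d+p)$, all entries of $\Phi$, $\Phi^{-1}$ and $G_g$ have $w_s\geq-c_4s$.

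The operator $\gamma-1$ does not lower valuations on $D_s$, and it raises them by at least $s$ on each graded piece. Hence $(\gamma-1)^d$ raises valuations on $D_s$ by at least $s$. As $\gamma^{p^t}-1\in(p,\gamma-1)^t$, the operators $\gamma^{p^t}-1$ tend to zero at a rate independent of $x$. By \eqref{eq:cramer} and the continuity of the action, for each $l\geq1$ there is an open subgroup $\Gamma_l\subset\Gamma$, independent of $x$, such that $w_s(G_g-1)\geq ls$ for $g\in\Gamma_l$.

Put $\epsilon_0=\min(s,1)$, and let $A_x$ be the quotient of $\cO_E$ by the ideal of elements of valuation at least $\epsilon_0$. It is a finite $\FF_p$-algebra. If a series $\sum a_iT^i$ with integral coefficients has $w_s\geq ls$ for an integer $l$, then $v(a_i)\geq s$ for $i<l$. Thus the images of $\Phi^{\pm1}$ and $G_g$ over $(k'\otimes A_x)((T))$ have poles of order at most $c_4$, and $G_g\equiv1\pmod{T^l}$ for $g\in\Gamma_l$.

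These bounds do not depend on $x$. Let $A=\prod_xA_x$, the product being taken over all $\Omega$-trianguline points. The matrices assemble to an étale $(\varphi,\Gamma)$-module over $(k'\otimes A)((T))$ with continuous action, that is, to a morphism $\Spec A\to\cX_d$. Since $\cX_d$ is limit preserving, this morphism factors through $\Spec A_0$ for a finitely generated $\FF_p$-algebra $A_0$. The pullback of $\cX_{d,\mathrm{red}}$ to $\Spec A_0$ is a closed subscheme containing $(\Spec A_0)_{\mathrm{red}}$. So its ideal $\mathfrak{n}$ satisfies $\mathfrak{n}^t=0$ for some $t$.

For each $x$, the morphism $\Spec A_x\to\cX_d$ classifies the reduction of $\rho_x$, so it also factors through $\Spf R$. Pulling back $\cX_{d,\mathrm{red}}$ in the two ways gives $IA_x=\mathfrak{n}A_x$. Therefore $I^tA_x=0$, and we can take $\epsilon=\epsilon_0/t$.
\end{proof}

\section{The maximum principle}
From now on we fix $\kappa$. We may enlarge $L$ so that it contains the values of $\kappa$. We write $\DD$ for the open unit disc over $L$ and $z$ for the coordinate on the rigid affine line $\Aone$.

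\subsection{Fredholm hypersurfaces}
We regard $\DD^l$, for $l\geq1$, as the space of characters of $\ZZ_p^l$. The functions on it which are bounded by $1$ form the Iwasawa algebra $\Lambda=\cO[[\ZZ_p^l]]$. Let $0\neq u\in\Lambda$, and let $P_0\subset\DD^l$ be the set of finite order characters at which $u$ does not vanish.

\begin{lem}\label{lem:torsion}
For $f\in\Lambda$ we have $\sup_{P_0}\abs{f}=\sup_{\DD^l}\abs{f}$.
\end{lem}
\begin{proof}
After scaling we may assume that $f$ and $u$ have non-zero images in the domain $k[[\ZZ_p^l]]$. It suffices to find finite order characters at which $fu$ has arbitrarily small valuation. If $l\geq2$, the surjections $\ZZ_p^l\to\ZZ_p^{l-1}$ give infinitely many prime ideals of height one in $k[[\ZZ_p^l]]$, and one of them does not contain the image of $fu$. This reduces us to $l=1$. In that case the Weierstrass preparation theorem shows that the valuation at a character of order $p^t$ is $O(p^{-t})$.
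\end{proof}

\begin{lem}\label{lem:fredholm}
Let $Z\subset\DD^l\times\Aone$ be a reduced closed analytic subspace of pure codimension one on which $\abs{z}\geq1$. Then the supremum of $\abs{z}^{-1}$ on $Z$ equals its supremum on $Z\cap(P_0\times\Aone)$.
\end{lem}
\begin{proof}
We first recall why $Z$ is the zero locus of a Fredholm series (cf.\ \cite[\S 1.3]{CM98}). Let $B\subset\DD^l$ be a closed polydisc, and extend scalars to a finite Galois extension whose value group contains its radius. The ring of functions on $B_t=B\times\{\abs{z}\leq p^t\}$ is then a Tate algebra, and so it is factorial. Thus the ideal of $Z$ on $B_t$ has a generator $Q_t$. Since $Z$ does not meet $z=0$, we can arrange that $Q_t|_{z=0}=1$.

The quotient $Q_{t+1}/Q_t$ is a unit on $B_t$. It therefore has the form $1+\sum_{i\geq1}u_iz^i$ with $\abs{u_i}\leq p^{-ti}$ on $B$. So the $Q_t$ converge to a generator $Q$ of the ideal sheaf of $Z$ on $B\times\Aone$, with $Q|_{z=0}=1$. Such a generator is unique, because units on $B\times\Aone$ do not depend on $z$. By uniqueness the generators descend to $L$, and they glue to
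$$Q=1+\sum_{i\geq1}q_iz^i\in\cO(\DD^l\times\Aone).$$
For $P\in\DD^l$ the Newton polygon of $Q(P,z)$ gives
$$\sup_{(P,z)\in Z}\abs{z}^{-1}=\sup_{i\geq1}\abs{q_i(P)}^{1/i}.$$
In particular $q_i\in\Lambda$, and the claim follows from Lemma \ref{lem:torsion}.
\end{proof}

By Theorem \ref{thm:EG} we can choose $h_1,\dots,h_m\in\fm_R$ lifting a system of parameters of $R/I$. Together with the weight, they define a morphism
$$\tau\colon\Xtri\to\cP:=\DD^m\times\cW.$$
Its source and target are both equidimensional of dimension $m+nd$.

\begin{prop}\label{prop:finite}
Let $f\in R$, and let $Y\subset\Xtri$ be the locus where $f\neq0$. The morphism $(\tau,(f\alpha)^{-1})\colon Y\to\cP\times\Aone$ is finite.
\end{prop}
\begin{proof}
Generators of $\fm_R$ embed $\fX$ as a closed subspace of some $\DD^l$. The space $Y$ is cut out in $\Xtri\times\Aone$ by the equation $zf\alpha=1$. Using the $\alpha_i$ and the graph of $\tau$, we can therefore view $Y$ as a closed subspace of
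$$(\DD^l\times\Gm^d)\times(\cP\times\Aone).$$
Let $V\subset\cP\times\Aone$ be an affinoid subdomain with preimage $Y_V$. On $Y_V$ we have $\abs{f\alpha}\geq c$ for some $c>0$. As $\abs{f}\leq1$, it follows from \eqref{eq:alpha} that $c\leq\abs{\alpha_i}\leq1$. Hence the parameters of the points of $Y_V$ lie in an affinoid subdomain $\Omega\subset\cT$.

By Theorem \ref{thm:tube}, the valuations of the elements of $I$ have a positive lower bound on $Y_V$. The same holds for the $h_i$, because $V$ is affinoid. The ideal $I+(h_1,\dots,h_m)$ contains a power of $\fm_R$, so the same holds for $\fm_R$. Thus $Y_V\subset B\times V$ for an affinoid subdomain $B\subset\DD^l\times\Gm^d$.

Choose a larger affinoid subdomain $B'$ in which $B$ is relatively compact. Then $Y_V$ is a closed subspace of both $B\times V$ and $B'\times V$. It is therefore affinoid and proper over $V$, and hence finite over $V$ by Kiehl's theorem \cite[\S 9.6]{BGR84}.
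\end{proof}

\begin{cor}\label{cor:max}
For $f\in R$, the supremum of $\abs{f\alpha}$ on $\Xtri$ equals its supremum on the points of $\Xtri$ with weight in $\cW_\kappa$.
\end{cor}
\begin{proof}
By Proposition \ref{prop:finite}, the image of $Y$ is a closed analytic subspace of $\cP\times\Aone$ of pure codimension one. On it we have $\abs{z}\geq1$ by \eqref{eq:alpha}. Each connected component of $\cP$ contains an $L$-point $(0,\kappa\chi_0)$ with $\chi_0$ of finite order. Translation by this point identifies the component with the space of characters of $\ZZ_p^{m+nd}$.

For $J\neq J'$ of the same size write $\chi_{J,J'}=\prod_J\chi_j\prod_{J'}\chi_j^{-1}$. The only algebraic character of finite order is the trivial one. So there is at most one finite order value of $\chi_{J,J'}$ for which $(\kappa\chi)_{J,J'}$ is algebraic. Hence, for a suitable $t\geq1$, every finite order $\chi$ with $\kappa\chi$ not generic is a zero of
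$$u(\chi)=\prod_{J,J'}\big(\chi_{J,J'}(1+p)^t-1\big).$$
This function is bounded by $1$ and is non-zero on each component. Now apply Lemma \ref{lem:fredholm} to each component of $\cP$.
\end{proof}

\subsection{Modifying the parameter}
A point of $\Xtri$ with weight in $\cW_\kappa$ need not lie in $U$. The next lemma shows that such points can be ignored.

\begin{lem}\label{lem:modify}
Let $(x,\delta)\in\Xtri\setminus U$ have generic weight. Then there is $\delta'$ with $(x,\delta')\in U$ and
$$\abs{\alpha(\delta)}\leq\abs{\pi_K}\,\abs{\alpha(\delta')}.$$
\end{lem}
\begin{proof}
Let $\delta'$ be as in Theorem \ref{thm:tri}(ii). Its weight is again generic, so $(x,\delta')\in U$. Fix $i$. By Theorem \ref{thm:KPX}(i), the condition
$$\Hom\Big(\cR_E(\delta_1\cdots\delta_i),\bigwedge\nolimits^iD(\rho_x)\Big)\neq0$$
is Zariski closed on $\Xtri$. It holds on $U$, so it holds at our point.

The module $\bigwedge^iD(\rho_x)$ is a successive extension of the $\cR_E(\prod_{j\in J}\delta'_j)$, where $J$ runs through the subsets of size $i$. By Theorem \ref{thm:KPX}(ii) there is such a $J$ with
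$$\delta_1\cdots\delta_i=\sigma^{\mathbf{l}_i}\prod_{j\in J}\delta'_j,\qquad l_{i,\sigma}\geq0\text{ for all }\sigma.$$
Genericity forces $J=\{1,\dots,i\}$. Consequently
$$\abs{\alpha(\delta)}=\abs{\pi_K}^{\sum_{i,\sigma}l_{i,\sigma}}\,\abs{\alpha(\delta')}.$$
The exponent is not zero, since $\delta\neq\delta'$.
\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:main}
For every $\kappa$ and every $f\in R[1/p]$ we have
$$\sup_{x\in S_\kappa}\abs{f(x)}=\sup_{(x,\delta)\in\Xtri}\abs{f(x)}.$$
The set $S_\kappa$ is Zariski dense in $\Spec R$.
\end{thm}
\begin{proof}
We may assume that $f\in R$. Let $C$ denote the left-hand side. It is at most the right-hand side, since $S_\kappa$ lies in the image of $U$. For $t\geq1$ put
$$C_t=\sup_{\Xtri}\abs{f^t\alpha}\leq1.$$
Consider a point $(x,\delta)\in\Xtri$ with weight in $\cW_\kappa$. If it lies in $U$, then $x\in S_\kappa$, and $\abs{f^t\alpha}\leq C^t$ at this point. If it does not, then Lemma \ref{lem:modify} gives
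$$\abs{f(x)^t\alpha(\delta)}\leq\abs{\pi_K}\,\abs{f(x)^t\alpha(\delta')}\leq\abs{\pi_K}\,C_t.$$
Corollary \ref{cor:max}, applied to $f^t$, now shows that $C_t\leq\max(C^t,\abs{\pi_K}C_t)$. Hence $C_t\leq C^t$. This means that
$$\abs{f(x)}\leq C\,\abs{\alpha(\delta)}^{-1/t}$$
at every point of $\Xtri$, and we let $t\to\infty$.

If $f$ vanishes on $S_\kappa$, then it vanishes on $\Xtri$ by what we have just proved. So $f=0$ by Theorem \ref{thm:tri}(iii).
\end{proof}

Every element $(a_\sigma)_\sigma$ of $\Qpbar^{\Sigma_K}$ is the tuple of Sen weights of a character of $\cO_K^\times$. To see this, take $\exp(\sum_\sigma a_\sigma\,\sigma\circ\log)$ on a small open subgroup and extend it, using that $\Qpbar^\times$ is divisible. The points of $S_\kappa$ have the same Sen weights as $\kappa$. We have thus proved parts (i) and (ii) of Theorem \ref{thm:intro}.

\begin{cor}\label{cor:cris}
For every regular weight $\bk$, the crystabelline points of weight $\bk$ are Zariski dense in $\Spec R$.
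\end{cor}
\begin{proof}
Put $\bk_i=(k_{\sigma,i})_\sigma$ and take $\kappa_i=\sigma^{\bk_i}$. Let $x\in S_\kappa$ have parameter $\delta$. A successive extension of rank one modules with locally algebraic parameters and strictly decreasing weights at every embedding is de Rham with these weights \cite[Proposition 2.6]{HS16}. So $\rho_x$ is potentially semistable of weight $\bk$. Its Weil--Deligne representation is a successive extension of the smooth characters $\delta_i\sigma^{-\bk_i}$. By genericity they are pairwise distinct on inertia. The Weil--Deligne representation is therefore their direct sum, with trivial monodromy operator, and $\rho_x$ is crystabelline. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of parts (iv) and (v) of Theorem \ref{thm:intro}]
Let $S$ be the set of crystabelline points of weight $\bk$. Let $\mu\subset G_K^{\mathrm{ab}}$ be the torsion subgroup, and let $\mathcal{C}\cong\widehat{\mathbb{G}}_m^{\,n+1}$ be the formal group of residually trivial characters of $G_K^{\mathrm{ab}}/\mu$. Let $R'$ be the quotient of $R$ on which the determinant agrees with $\psi$ on $\mu$. Then $R'[1/p]$ is a direct factor of $R[1/p]$, so the points of $S$ lying on it are dense in its spectrum.

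As in \cite[\S 5]{BIP23a}, the map $(\rho,\theta)\mapsto\rho\otimes\theta$ identifies $\Spf R^\psi\times\mathcal{C}$ with the pullback of the $d$-th power map of $\mathcal{C}$ along $\psi^{-1}\det\colon\Spf R'\to\mathcal{C}$. Hence $R^\psi[[t_0,\dots,t_n]]$ is finite free over $R'$, and the preimage of $S$ is dense in $\Spec R^\psi[[t_0,\dots,t_n]][1/p]$. At a point $(\rho,\theta)$ of this preimage, $\theta^d$ is de Rham of weight zero. So $\theta$ has finite order on inertia, and $\rho$ is crystabelline of weight $\bk$. Projecting to $\Spec R^\psi[1/p]$ gives (iv).

For (v), let $\mathfrak{p}_x\subset R$ be the kernel of evaluation at $x$. The ideals $\mathfrak{p}_x$ with $x\in S$ are closed, and their intersection is zero. The kernel of the map from $R$ to the given Artinian algebra is open. Since $R$ is compact, this kernel contains $\mathfrak{a}=\mathfrak{p}_{x_1}\cap\dots\cap\mathfrak{p}_{x_t}$ for some $x_1,\dots,x_t\in S$. The algebra $R/\mathfrak{a}$ has the required properties.
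\end{proof}

\end{document}
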